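# Long-time derivation of the Boltzmann equation in a container with thermal walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Boltzmann equation with Maxwell's diffuse boundary condition from a gas of hard spheres, in any bounded $C^2$ domain and with an arbitrary wall temperature profile. The derivation holds on every time interval on which the Boltzmann solution has a Gaussian upper bound. No smallness or smoothness of the solution is assumed. The microscopic wall adsorbs particles and re-emits them after a random time that vanishes in the limit.

## 1. The result

### 1.1 The gas and the equation

Let $\Omega\subset\mathbb R^3$ be bounded and open, with $C^2$ boundary and inner normal $\mathbf n$. Convexity is not assumed. The wall is described by a measurable function $M(y,v)\ge0$, defined for $y\in\partial\Omega$ and $v\cdot\mathbf n>0$, with $\int M\,v\cdot \mathbf n\,dv=1$. The main example is
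$$M(y,v)=\frac{e^{-|v|^2/2\Theta(y)}}{2\pi\Theta(y)^2},$$
where the temperature $\Theta$ is any measurable function between two positive constants.

The particles are spheres of diameter $\varepsilon$ with centres in $\overline\Omega$.

- *Flying* particles move in straight lines and collide elastically.
- A particle whose centre reaches $y\in\partial\Omega$ is *adsorbed* there. It then has velocity zero and takes no part in collisions.
- An adsorbed particle has a Poisson clock of rate $1/\theta$. When the clock rings, the particle is emitted from $y$ with velocity law $M(y,v)\,v\cdot\mathbf n\,dv$. If a flying centre is within $\varepsilon$ of $y$, the emission is *blocked* and the particle waits for the next ring.

Initially all particles are flying. They form a Poisson process of intensity $\varepsilon^{-2}f_0$, conditioned on having no overlap.

The dynamics is almost surely well defined. Indeed, there are finitely many rings in bounded time, the law stays absolutely continuous, and the hard-sphere flow in $\mathbb R^3$ is defined almost everywhere and has finitely many collisions [1, 4].

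Give $\mathbb X=(\Omega\times\mathbb R^3)\sqcup\partial\Omega$ the measure $dx\,dv\sqcup\theta\,dS$. The correlation function $f_k^\varepsilon(t)$ is the density on $\mathbb X^k$ of
$$\varepsilon^{2k}\,\mathbb E\sum_{i_1,\dots,i_k\text{ distinct}}\delta_{(z_{i_1}(t),\dots,z_{i_k}(t))}.$$

For $\omega\in S^2$ put $p=((v_*-v)\cdot\omega)_+$, $v'=v+((v_*-v)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. Extend functions by zero outside $\overline\Omega$. For $\varepsilon\ge0$ set
$$Q_\varepsilon(a,b)=\iint p\,1_{p>\varepsilon^2}\,a(x,v')\,b(x+\varepsilon\omega,v_*')\,d\omega\,dv_*,$$
$$\nu_\varepsilon(b)=\iint p\,b(x-\varepsilon\omega,v_*)\,d\omega\,dv_*,\qquad Jb(y)=\int_{v\cdot\mathbf n<0}b(y,v)|v\cdot\mathbf n|\,dv .$$
The Boltzmann equation with diffuse boundary condition is
$$(\partial_t+v\cdot\nabla_x)f=Q_0(f,f)-f\nu_0(f),\qquad f=M\,Jf\ \text{ for }v\cdot\mathbf n>0,\qquad f(0)=f_0. \tag{1}$$
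Transport equations are understood along almost every characteristic.

**Theorem.** *Let $T,B,\beta>0$ be arbitrary. Suppose that $M\le Be^{-16\beta|v|^2}$ and that (1) has a solution on $[0,T]$ with $0\le f\le Be^{-16\beta|v|^2}$. Let $\varepsilon\to0$ and $\theta\to0$ with $\theta\ge\varepsilon^{1/6}$. Then, for every $k$,*
$$\sup_{t\le T}\|f_k^\varepsilon(t)-f(t)^{\otimes k}\|_{L^1(\mathbb X^k)}\longrightarrow0,$$
*where $f=0$ on adsorbed states.*

The cases $k=1,2$ give the law of large numbers for the empirical measure. The hypothesis holds for some $T>0$ for all Gaussian-bounded $f_0\ge0$ and $M$ (see the end of §2). A diagonal argument gives the following consequence.

**Corollary.** *Suppose the hypothesis holds for every $T$, and $f(t)\to F$ in $L^1$ as $t\to\infty$. Then there are $T_\varepsilon\to\infty$ such that $f_k^\varepsilon(t_\varepsilon)\to F^{\otimes k}$ in $L^1$ for every $k$, whenever $t_\varepsilon\to\infty$ and $t_\varepsilon\le T_\varepsilon$.*

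For smooth connected domains and nearly constant $\Theta$, Esposito, Guo, Kim and Marra [10] construct a non-equilibrium stationary solution $F$. They prove that it attracts nearby data of the same mass in a Gaussian-weighted sup norm. By the corollary, the particle system reaches these heat-conducting steady states.

### 1.2 Previous results and what is new

Lanford [14] derived the equation for short times. With boundaries, short-time theorems are due to Dolmaire [9], for the specular half-space, and to Le Bihan [15], for a flat slab whose walls randomize direction but conserve energy. Le Bihan identifies general domains and thermal walls as problems beyond his method.

Deng, Hani and Ma reached arbitrary times in $\mathbb R^d$ [6] and on the torus [7]; see the survey [3]. This has been extended to higher-dimensional tori [12] and to short-range potentials [8, 16]. These long-time results have no walls.

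To my knowledge, the theorem is the first long-time derivation with a boundary. It is also the first derivation, even for short times, with non-isothermal walls in a general domain.

As in [6], the theorem assumes that the Boltzmann solution exists. It also uses the small residence time $\theta$, and does not cover instantaneous re-emission.

### 1.3 Method

We expand the BBGKY hierarchy backwards and subtract a Boltzmann-type solution from each newly created particle. A particle centred in this way contributes only through an unlikely encounter. This gives bounds $f_k\le C^k$, up to tiny $L^1$ errors, with $C$ uniform on $[0,T]$.

Encounters would cease to be unlikely inside a persistent dense clump. We exclude such clumps by a convexity estimate and by a modification of the dynamics that, with high probability, never acts. No molecule-cutting algorithm is needed.

Centred correlation functions appear in [17], and the pruning of fast-growing histories in [2]. Modified dynamics and a hierarchy of logarithmic scales are used in [6]. Lemma 2 is in the spirit of [13, 18], and the iterated smoothing in Lemma 1 is in the spirit of [11].

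Throughout, $\varepsilon$ is small, $C$ depends only on $\Omega,B,\beta,T$, and $c>0$ is a small absolute constant. We write $\ell=\log(1/\varepsilon)$ and $E=\sum|v_i|^2$.

## 2. A reference solution

**Lemma 1.** *There is a function $g=g^\varepsilon$ on $[0,T]\times\mathbb X$ solving*
$$(\partial_t+v\cdot\nabla_x)g=Q_\varepsilon(g,g)-g\nu_\varepsilon(g),\qquad \theta\,\partial_tg(y)=Jg(y)-g(y), \tag{2}$$
*with $g(y,v)=M(y,v)g(y)$ for $v\cdot\mathbf n>0$, $g(0,x,v)=f_0$ and $g(0,y)=0$. It satisfies $0\le g\le Ce^{-8\beta|v|^2}$ and $\sup_t\|g-f\|_{L^1(\mathbb X)}\to0$.*

*Proof.* Put $\gamma=8\beta/T$ and $\mu=e^{-(16\beta-\gamma t)(1+|v|^2)}$. Let $t_b(x,v)$ be the backward exit time, and write $x_s=x-sv$. The interior ball condition gives
$$t_b(y,v)\ge |v\cdot\mathbf n|/(C|v|^2)\qquad(y\in\partial\Omega,\ v\cdot\mathbf n<0). \tag{3}$$

For $0\le a\le A\mu$, let $\Phi(a)$ solve $(\partial_t+v\cdot\nabla_x+\nu_\varepsilon(a))\Phi=Q_\varepsilon(a,a)$, with datum $f_0$ and inflow $M\int_0^t\theta^{-1}e^{-s/\theta}Ja(t-s)\,ds$. Energy conservation gives $0\le\Phi(a)\le C_A\mu$. For two such functions,
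$$|\Phi(a)-\Phi(\tilde a)|/\mu\le\mathcal K(|a-\tilde a|/\mu),$$
where, with $u=0$ at negative times,
$$\begin{aligned}\mathcal Ku={}&C_A\int_0^{t\wedge t_b}(1+|v|)e^{-\gamma s(1+|v|^2)}\iint e^{-4\beta|v_*|^2}\big[u(t-s,x_s,v')\\&\qquad+u(t-s,x_s+\varepsilon\omega,v_*')+u(t-s,x_s-\varepsilon\omega,v_*)\big]\,d\omega\,dv_*\,ds\\&+C_A1_{t_b<t}\int_0^\infty e^{-s}\int_{v_*\cdot\mathbf n<0}u(t-t_b-\theta s,x_{t_b},v_*)\,|v_*\cdot\mathbf n|\,e^{-4\beta|v_*|^2}dv_*\,ds .\end{aligned}$$
Call the two parts the collision step and the wall step. In the norm $\sup e^{-\Lambda t}|u|$, the collision step tends to zero as $\Lambda\to\infty$. By (3), so does the square of the wall step. Hence $\sum_j\|\mathcal K^j\|_{\infty\to\infty}$ is bounded uniformly in $\varepsilon$.

Call a uniformly bounded family $u_\varepsilon\ge0$ *negligible* if it tends to zero locally in measure, both in $[0,T]\times\Omega\times\mathbb R^3$ and on the outgoing boundary. By Fubini and the collision change of variables, $\mathcal K$ preserves negligible families. We claim that also
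$$\|\mathcal K^3u_\varepsilon\|_\infty\to0 .$$

Take any sequence of starting states. The collision step has mass $O(1/(1+|v|))$, so for that step we may assume that the starting velocities are bounded. Pass to a subsequence and, by dominated convergence, fix the parameter $s$ of the first step. Time and position after this step then converge to a fixed $(\bar t,\bar x)$. The new velocity $v_1$ converges to an almost everywhere submersive function of the remaining parameters. Both convergences are locally $C^1$.

By Sard's theorem, for almost every $v_1$ one of two cases holds.

- *The backward ray from $\bar x$ first meets the wall at a positive time, transversally.* The maps $(s,v_1)\mapsto(\bar t-s,\bar x-sv_1)$ and $v_1\mapsto(\bar t-t_b,\bar x-t_bv_1)$ are local diffeomorphisms. So the state after the second step converges, locally in $C^1$, to an almost everywhere submersion into the interior or boundary state space. The integral of the negligible family $\mathcal Ku_\varepsilon$ therefore tends to zero.
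- *The ray leaves $\overline\Omega$ immediately and transversally.* Only the wall step survives as second step. It lands at $(\bar t,\bar x)+o(1)$, with a new velocity in the first case. Apply the preceding argument to $u_\varepsilon$ and the third step.

This proves the claim.

Set $g_0=f$ and $g_{j+1}=\Phi(g_j)$. Choose $A$ with $g_0,\dots,g_3\le(A-1)\mu$. By continuity of translations in $L^1$, the source and inflow in the equation for $g_1-f$ tend to zero in $L^1$. Thus $u_\varepsilon=|g_1-f|/\mu$ is negligible. The same reasoning gives $\sup_t\|g_{j+1}-g_j\|_1\to0$ for $j=0,1,2$.

Finally, $\sum_{j\ge3}\|\mathcal K^ju_\varepsilon\|_\infty\to0$. By induction all iterates stay below $A\mu$, and they converge to the required solution. ∎

*Local existence for (1).* Take $\varepsilon=\theta=0$. Choose $A'$ large, then $A''\gg A'$, then $T$ small. The map $\Phi$ preserves the bound $0\le a\le(A'+A''1_{t_b<t})\mu$: the collision contribution is $O(T)\mu$, and (3) gives $Ja\le CA'+o(1)A''$ with $C$ independent of $T$. The iterates converge because $\sum\|\mathcal K^j\|<\infty$.

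## 3. An auxiliary gas and its hierarchy

Set
$$r=\varepsilon^{0.999},\qquad w=\varepsilon^{0.4},\qquad\kappa=\varepsilon^{-0.18}.$$
A flying particle is *cold* if $\operatorname{dist}(x,\partial\Omega)\le r$ and $|v|\le w$. A flying pair is *cold* if $|x_i-x_j|\le r$ and $|v_i-v_j|\le w$. Let $\mathfrak c$ be the total number of cold particles and cold pairs. The *impulse* of a collision is $|(v_i-v_j)\cdot\omega|$.

In the auxiliary gas, each cold particle and each cold pair is removed at rate $\kappa$. A pair colliding with impulse at most $\varepsilon^2$ is removed at once. We write $f_k$ for the correlation functions of this gas.

**Lemma 2.** *Consider $k$ hard spheres in $\mathbb R^3$.*

*(a) The sum of all impulses is at most $k^{3/2}E^{1/2}$.*

*(b) Let $x_i$ be a particle, and $x_j$ a particle or a fixed point. The total time during which $|x_i-x_j|\le r$ and $|v_i-v_j|\ge w$ is at most $Ck^{3/2}E^{1/2}r/w^2$.*

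*Proof.* Let $e(x)=x/|x|$ and $I=\sum_{i<j}e(x_i-x_j)\cdot(v_i-v_j)$. Then $|I|\le k^{3/2}E^{1/2}$, and $I$ is nondecreasing in free flight. A collision of $i,j$ with impulse $p$ increases their own term by $2p$. The terms involving a third particle $l$ change by
$$p\,e(x_i-x_j)\cdot\big(e(x_i-x_l)-e(x_j-x_l)\big),$$
which is nonnegative because $e$ is the gradient of a convex function. This proves (a).

For (b), put $y=x_i-x_j$ and $a(y)=(r^2+|y|^2)^{1/2}$. The function $a$ is convex, $|\nabla a|\le1$, and $\nabla^2a\ge1/(3r)$ for $|y|\le r$. Integrate
$$d(\nabla a\cdot\dot y)=\nabla^2a(\dot y,\dot y)\,dt+\nabla a\cdot d\dot y$$
and use (a). ∎

Let $\mathcal W$ be one plus the sum of the particle number, the initial and emitted energies, and the numbers of rings, wall hits and collisions on $[0,T]$. Apply (a) between adsorptions, emissions and removals. Since $f_k(0)\le f_0^{\otimes k}$, we get
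$$\mathbb E\,\mathcal W^m\le(m/\varepsilon)^{Cm}\qquad(m\ge1). \tag{4}$$

Let $\Sigma$ be the union of the hypersurfaces $\{x_i\in\partial\Omega\}$ and $\{|x_i-x_j|=\varepsilon\}$, for flying particles. It carries the flux measure, which is area times absolute normal speed.

The hierarchy follows as usual (cf. [5]) by summing a test function over $k$-tuples and taking the expectation of its increments. All jump intensities are finite by (4). They are absolutely continuous, since each elementary move preserves null sets. Thus $f_k$ is absolutely continuous along almost every characteristic, and its traces on $\Sigma$ are the intensities of collisions, adsorptions and emissions.

Write $f_k=\langle\varphi(z_1)\cdots\varphi(z_k)\rangle$, where $\varphi$ is a formal symbol. The bracket is linear, and vanishes when two flying arguments overlap. Put $\varphi_i=\varphi(z_i)$. Then
$$\Big(\partial_t+\sum v_i\cdot\nabla_{x_i}+\kappa\mathfrak c\Big)f_k$$
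is the sum over $i$ of the brackets in which $\varphi_i$ is replaced by
$$Q_\varepsilon(\varphi,\varphi)-\varphi_i\nu_\varepsilon(\varphi)-\varphi_i\mathfrak r\quad\text{(flying)},\qquad\theta^{-1}(J\varphi-\varphi_i+\varphi_i\mathfrak b)\quad\text{(adsorbed)}.$$
All operators are evaluated at $z_i$, and
$$\mathfrak r=\kappa\varepsilon^{-2}\!\!\int_{\substack{|x-x_i|\le r\\|v-v_i|\le w}}\!\!\varphi\,dx\,dv,\qquad\mathfrak b=\iota-(1-\iota)\sum_{m=1}^{27}\frac1{m!}\Big(-\varepsilon^{-2}\!\!\int_{|x-x_i|<\varepsilon}\!\!\varphi\,dx\,dv\Big)^m .$$
Here $\iota$ indicates that a flying member of the tuple is within $\varepsilon$ of $x_i$. The formula for $\mathfrak b$ is inclusion–exclusion over the at most 27 blocking particles.

At an emission, $\varphi(y,v)$ is replaced by $M\varphi(y)(1-\mathfrak b)$. At a collision within the tuple, the outgoing trace equals the incoming trace if the impulse exceeds $\varepsilon^2$, and vanishes otherwise.

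For functions given in the interior and on $\Sigma$, over a time interval $I$, we use the norm
$$\|H\|_*=\sup_{t\in I}\int(1+E)|H|+\int_I\int_\Sigma|H| .$$

## 4. The backward expansion

### 4.1 Centring

Put $\psi=\varphi-g$. Declare each particle *plain* or *centred*, and set
$$G=\Big\langle\prod_{\rm plain}\varphi_i\prod_{\rm centred}\psi_i\Big\rangle .$$
A centred flying particle $i$ is *in conflict* in either of these cases:

- **(V)** $|v_i|\le w$, or $|v_i-v_j|\le w$ for another flying particle $j$.
- **(X)** It overlaps another flying particle $j$, or touches it and is about to overlap it in the backward motion.

In the absence of conflicts, only plain particles collide or contribute to $\mathfrak c$. Subtracting (2) shows that
$$\Big(\partial_t+\sum v_i\cdot\nabla_{x_i}+\kappa\mathfrak c+\sum_{\rm flying}\nu_\varepsilon(g)(z_i)+\theta^{-1}\#\{\text{adsorbed}\}\Big)G$$
is the sum over $i$ of the brackets in which the factor of $i$ is replaced by
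$$Q_\varepsilon(\psi,\psi)+Q_\varepsilon(\psi,g)+Q_\varepsilon(g,\psi)-\varphi_i\nu_\varepsilon(\psi)+1_{i\text{ plain}}\,Q_\varepsilon(g,g)-\varphi_i\mathfrak r \tag{5}$$
if $i$ is flying, and by $\theta^{-1}$ times
$$J\psi+1_{i\text{ plain}}\,Jg+\varphi_i\mathfrak b \tag{6}$$
if $i$ is adsorbed. To evaluate $\iota$, first expand $\psi=\varphi-g$ for the flying particles within $\varepsilon$ of $x_i$.

When a flying particle reaches the wall backwards, its factor becomes
$$M\big(\varphi(y)-\varphi(y)\mathfrak b\big)\ \text{ if plain},\qquad M\big(\psi(y)-\varphi(y)\mathfrak b\big)\ \text{ if centred}. \tag{7}$$
In (7), $\iota=0$.

We distinguish three kinds of terms, in addition to the $\iota$ term.

- The first four terms of (5), and $J\psi$, are *birth terms*. The one or two new centred particles form a *unit*.
- $Q_\varepsilon(g,g)$ and $Jg$ are *closing terms*. They are available only to plain particles.
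- The $\mathfrak r$ term and the terms $m\ge1$ of $\mathfrak b$ are *exceptional*.

### 4.2 A random representation

We sample the iterated Duhamel formula by a process in backward time $u$, carrying a signed weight $W$. Start at physical time $t$ with $k_0$ plain particles $Z$, of energy $E_0$, and with $W=1$.

To *uncentre* a particle means to replace its factor $\psi$ by $2\varphi$ or $-2g$, each with probability $1/2$. The particle becomes plain or disappears. Numerical factors always go into $W$.

1. **Motion.** Flying particles follow the backward hard-sphere flow. The weight is multiplied by $\exp\int\sum_{\rm flying}(1-\nu_\varepsilon(g))\,du$.
2. **Rings.** Flying particles ring at rate $1$, and adsorbed particles at rate $1/\theta$. When $i$ rings, uncentre the other member of its unit, if there is one. If $i$ is adsorbed, also uncentre every other unit having a flying member within $\varepsilon$ of $x_i$. Then choose a term of (5) or (6).
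3. **Wall hits.** Choose a term of (7). If it is exceptional, uncentre the other member of the unit, if there is one. Otherwise the unit persists.
4. **Conflicts.** Resolve conflicts one at a time, in lexicographic order of the particle labels. Uncentre the unit of $i$, and that of its partner $j$ if $j$ is centred.
5. **Killing.** Set $W=0$ and end the process at rate $\kappa\mathfrak c$. Do the same at a collision of impulse at most $\varepsilon^2$, when two plain flying particles overlap, or when a sample is inadmissible ($p=0$, a position outside $\overline\Omega$, or the wrong sign of $v\cdot\mathbf n$).

In each choice, the exceptional terms share total probability $\varepsilon^{1/2}$. The other available terms share the rest equally; the $\iota$ term is available only if $\iota=1$.

Closing terms are evaluated exactly. In the other terms, $\omega$ is sampled uniformly, velocity integration variables with density proportional to $e^{-\beta|v|^2/4}$, and exceptional positions uniformly in their balls. The weight is multiplied by the coefficient of the term divided by its sampling density.

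Let $k_u$ be the particle number, and $n$ the number of rings and wall hits. Let $\mathcal E$ be $E_0$ plus the sum of the squares of all sampled velocities. Fix $P$, bounded by a fixed power of $\ell$. That power affects only how small $\varepsilon$ must be.

We stop when $\max(k_u,n,\mathcal E)>P$, when the chosen initial time is reached, or at an additional barrier on $k_u$ specified later. Conflicts are not resolved after stopping. Call the stopping time $\sigma$. There are at most $3P$ intervals of pure hard-sphere motion, on which all speeds are at most $\sqrt P$. Duhamel's formula gives
$$f_{k_0}(t,Z)=\mathbb E\big[W\,G(t-\sigma,Z_\sigma)\big]\quad\text{for a.e. }Z. \tag{8}$$
The next lemma also shows that every term of this finite expansion is well defined.

**Lemma 3.** *For $H\ge0$,*
$$\int\mathbb E\big[|W|H(t-\sigma,Z_\sigma)\big]\,dZ\le\varepsilon^{-CP}\max\|H\|_*,$$
*where the maximum is over particle numbers at most $P+27$ and choices of centred particles.*

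*Proof.* The expansion has at most $CP$ elementary steps. We show that each has norm at most $\varepsilon^{-C}$ for $\|\cdot\|_*$.

For uncentring, use $\|g\otimes H\|_*\le Ck\|H\|_*$.

In (5)–(7), the terms $Q_\varepsilon(\psi,\psi)$, $\varphi_i\nu_\varepsilon(\psi)$ and $J\psi$ are flux integrals over $\Sigma$, up to powers of $\varepsilon$. The other terms are bounded in $L^1$ by interior integrals with weight $1+E$, using the collision change of variables where necessary. Hence the source and inflow for the next transport step have $L^1$ norm at most $\varepsilon^{-C}\|H\|_*$.

The flow preserves volume and flux. It is used only for $k,E\le P$. By Lemma 2(a), a surviving trajectory meets $\Sigma$ at most $C\varepsilon^{-2}P^2$ times. So the transport step has the required norm too. ∎

## 5. Estimates for the process

### 5.1 Rare events

Put $h=r/(4\sqrt P)$. A ring is *crowded* if, just before it, another flying particle is within $r$ of the ringing one. A resolved conflict is an *accident* of the unit of $i$ if it has type (V), or has type (X) and occurs at least $h$ after the birth of that unit.

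Let $\rho$ be the sum of four counts:

1. exceptional terms used;
2. rings occurring less than $h$ after the preceding ring;
3. crowded rings;
4. accidents.

Suppose a unit is born at an uncrowded ring. For a time $h$, the other flying particles stay more than $2\varepsilon$ away from the particles issuing from that ring, unless another ring or exceptional term intervenes. If two particles issue from the ring, they separate along straight lines. So every conflict that is not an accident can be charged to a crowded birth, or to the next ring or exceptional term. There are therefore at most $2\rho$ resolved conflicts.

A birth term at a centred particle replaces one unit by another. Call a unit *lost* if it ends in any other way. This requires a conflict, a crowded ring or an exceptional term, and each of these ends a bounded number of units. Hence
$$\text{at most }C\rho\text{ units are lost.} \tag{9}$$

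**Lemma 4.** *Uniformly in the starting state, $\mathbb P(\rho\ge m)\le4\varepsilon^{m/8000}$ for $m\ge1$.*

*Proof.* It suffices to show that each count is at least $m$ with probability at most $\varepsilon^{m/2000}$.

For the first two counts, union bounds give $(CP\varepsilon^{1/2})^m$ and $(CP^2h/\theta)^m$.

*Crowded rings.* The total ring rate is at most $P/\theta$. While $\mathfrak c\ge1$, the killing rate is at least $\kappa$. So $m$ rings during such periods have probability at most $(P/(\kappa\theta))^m$, and $1/(\kappa\theta)\le\varepsilon^{0.013}$.

While $\mathfrak c=0$, a flying particle within $r$ of another particle has relative speed greater than $w$. This includes the case where the other particle is adsorbed. By Lemma 2(b), such periods have total length at most $P^Cr/w^2$. Thus $m$ rings in them have probability at most $(P^Cr/(w^2\theta))^m$, and $r/(w^2\theta)\le\varepsilon^{0.03}$.

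*Accidents.* Number particles and units in order of creation. Let the $j$-th unit use the $j$-th sample $\xi_j=(\omega,v_*)$ of an independent sequence. Give each particle its own supply of clocks and other random choices, and use one exponential variable for killing. All these variables are independent.

Suppose that the first $m$ accidents belong, in order, to units $j_1,\dots,j_m$. These indices are distinct, and there are at most $(CP)^m$ possibilities.

For $l\le m$, define a run $R_l$ with the same random variables, except that the members of units $j_l,\dots,j_m$ are discarded at birth. They retain their labels, and their samples are ignored. Thus $R_l$ does not depend on $\xi_{j_l},\dots,\xi_{j_m}$.

In the true run, none of these units has ended before the $l$-th accident. So none has influenced any particle outside itself. Up to that moment, $R_l$ is therefore the true run with these units deleted. It has not stopped, because its counters are no larger.

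In particular, $R_l$ determines the birth time of unit $j_l$ and the state $(x,v)$ of its parent. The accident implies either $|v_*-v|\le w$, or that a member of the unit has a velocity $\tilde v$, with $|\tilde v|\le\sqrt P$, satisfying one of the following:

- $\tilde v$ is within $w$ of $0$, or of a velocity occurring in $R_l$.
- $|x-u\tilde v-y(u)|\le2\varepsilon$ at some time $u\ge h$ after birth, for a trajectory $y$ of $R_l$.

By Lemma 2(a), the velocities of $R_l$ are covered by $P^C/w$ balls of radius $w$. The first set thus has volume at most $P^Cw^2$. For the second set, use a time mesh of size $\varepsilon/\sqrt P$ on each trajectory. It covers the set by balls of radius $C\varepsilon/u$, of total volume at most $P^C(\varepsilon/h)^2\le P^C\varepsilon^{0.002}$.

The velocity $\tilde v$ is $v_*$, $v'$ or $v_*'$. Given $\omega$, the last two have bounded densities on the line $v+\mathbb R\omega$ and on the plane $v+\omega^\perp$, respectively. Averaging over $\omega$, the density of $\tilde v$ is at most $C(1+|\tilde v-v|^{-2})$. A set of volume $V\le1$ therefore has probability at most $CV^{1/3}$.

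Consequently $\xi_{j_l}$ lies in a set determined by $R_l$, of probability at most $P^C\varepsilon^{1/1500}$. Integrate successively in $\xi_{j_m},\dots,\xi_{j_1}$, and sum over the indices. The result is at most $(P^C\varepsilon^{1/1500})^m$. ∎

### 5.2 Weights

**Lemma 5.** *For every $A\ge1$ there is $C_A$ such that, for $\alpha\in[2\beta,8\beta]$,*
$$|W|A^{k_\sigma}e^{-\alpha E_\sigma}\le e^{-\alpha E_0/2}\,\varepsilon^{c\rho}\exp\Big(C_Ak_0+C_A\!\int_0^\sigma\! k_u\,du-k_\sigma-2n-\frac\beta4\mathcal E\Big)X, \tag{10}$$
*where $X\ge0$ and $\|X\|_{L^{4/3}(\mathbb P)}\le2$.*

*Proof.* Every velocity that leaves the system brings a factor at most $Ce^{-\alpha|v|^2}$, through $g$, $M$ or a closing term. A flying ring may bring an additional factor $1+|v_i|$. By energy conservation, the Gaussian factors and $e^{-\alpha E_\sigma}$ multiply to $e^{-\alpha\mathcal E}$.

Each sampled velocity costs at most $Ce^{\beta|v_*|^2/2}$. Exceptional choices cost only a constant, since $\kappa\varepsilon^{-2}r^3$ and $\varepsilon$ are at most $\varepsilon^{1/2}$. Also $k_\sigma\le k_0+27n$. So, for some $D=D(A)\ge2$, the left side of (10) is at most
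$$e^{-\alpha E_0/2-k_\sigma-2n-\beta\mathcal E/4}\cdot D^{k_0+n}e^{\int k}\,e^{-\beta\mathcal E/4}\prod_{\text{flying rings}}(1+|v_i|). \tag{11}$$

We next bound $n$. Let $n_f$ count flying rings, $n_w$ wall hits, and $n_r$ *releases*, meaning uses of $J\psi$. Counting flying and adsorbed particles gives
$$n\le k_0+n_f+2n_w+\rho,\qquad n_w\le k_0+n_f+27\rho+n_r,\qquad k_\sigma\le k_0+n_f+27\rho .$$

Call a release *short* if its velocity is admissible and has $t_b<\delta$. Let $n_s$ count short releases. A released particle moves in a straight line until it rings, its unit is lost, it hits the wall, or the process ends. By (9),
$$n_r\le C(k_0+n_f+\rho)+\delta^{-1}\!\int k+n_s .$$
With $S=2n_s-n_r$, it follows that
$$n\le C\Big(k_0+n_f+\rho+\delta^{-1}\!\int k\Big)+2S .$$
Insert this in (11). Three factors remain to be estimated.

By (3), each release is short with conditional probability at most $\eta(\delta)$, where $\eta(\delta)\to0$ as $\delta\to0$. Choose $\delta$ so that $\eta D^{28}+D^{-28}\le1$. Then $D^{28S}$ is a supermartingale, and $\|D^{2S}\|_{14}\le1$.

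By Lemma 4, $\|(D^C\varepsilon^{-c})^\rho\|_{14}\le2$ for $c=10^{-6}$.

Finally, put $a(v)=(D^C(1+|v|))^{5/3}$. The process
$$\prod_{\text{flying rings}}a(v_i)\,\exp\Big(-\int\sum_{\rm flying}a(v_i)\,du\Big)$$
is a supermartingale. Since $5/3<2$, we have $\sum a(v_i)\le\beta\mathcal E/(4T)+C_Ak_u$. Hence
$$e^{-\beta\mathcal E/4}\prod_{\text{flying rings}} D^C(1+|v_i|)\le e^{C_A\int k}X_1,\qquad\|X_1\|_{5/3}\le1 .$$
Hölder's inequality concludes the proof, because $\frac35+\frac2{14}<\frac34$. ∎

## 6. A priori bounds on the whole time interval

Let $s\ge\ell^{10}$ be bounded by a fixed power of $\ell$. We use two properties.

- $\mathbf A(t,s)$: for $k\le s$, we have $f_k(t)\le A_0^ke^{-4\beta E}+e_k$ with $\|e_k\|_1\le e^{-s^2}$.
- $\mathbf B(I,s)$: for $k\le s^{1/3}$, we have $f_k\le A_1^ke^{-2\beta E}+e_k$ on $I$, in the interior and on $\Sigma$, with $\|e_k\|_*\le e^{-\sqrt s/5}$.

The essential point of the next proposition is that $A_0$ does not depend on $A_1$.

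**Proposition 6.** *There is $A_0=A_0(\Omega,B,\beta,T)$ such that, for any fixed $A_1$ and small $\varepsilon$, $\mathbf B([0,t],s^{20})$ implies $\mathbf A(t,s)$.*

*Proof.* Use (8) with $k_0\le s$ and $P=s^4$, running back towards time zero. Stop also when
$$k_u>K(u):=s^3e^{\lambda u},$$
where the constant $\lambda$ is chosen below.

**Histories that reach time zero.** Let $q$ be the final number of units. If a particle is adsorbed, then $G(0)=0$. Otherwise the particles are $\varepsilon$-separated, and the definition of the initial law gives
$$f_k(0)=f_0^{\otimes k}\,\mathbb P\Big(\text{no initial centre lies in }\bigcup_iB(x_i,\varepsilon)\Big). \tag{12}$$
Hence $|G(0)|$ is at most $f_0^{\otimes k}$ times the probability that the ball of every centred particle is occupied. At least $q/125$ of these balls are disjoint. Since $f_m(0)\le f_0^{\otimes m}$, that probability is at most $(C\varepsilon)^{q/125}$. Thus
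$$|G(0)|\le B^ke^{-8\beta E}\varepsilon^{cq}.$$

By (9), the number of units never exceeds $q+C\rho$. The same bound holds for the number of birth terms used at plain particles. Let $n_c$ count flying rings of centred particles. Then
$$\sup_uk_u\le k_0+C(q+\rho)+n_c .$$
The integrated rate of $n_c$ is at most $C(q+\rho)$. For any fixed $a>0$, its exponential supermartingale gives
$$e^{an_c}\le e^{C_a(q+\rho)}X',\qquad\|X'\|_4\le1.$$
Apply (10) with $A=1+B$ and $\alpha=8\beta$. We obtain
$$|W\,G(0)|\le C^{k_0}e^{-4\beta E_0}(C\varepsilon^c)^{q+\rho}XX',\qquad\mathbb E[XX']\le2. \tag{13}$$
These histories contribute at most $A_0^{k_0}e^{-4\beta E_0}$, with $A_0\ge B$ independent of $A_1$ and $\lambda$.

**Histories that stop earlier.** Expanding the centred factors and using $\mathbf B$ gives
$$|G|\le(A_1+C)^ke^{-2\beta E}+\tilde e,\qquad\|\tilde e\|_*\le(CP)^{2P}e^{-s^{10}/5}.$$
By Lemma 3, $\tilde e$ contributes at most $\exp(Cs^4\ell-s^{10}/5)$ in $L^1$.

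For the Gaussian part, use (10) with $A=A_1+C$ and $\alpha=2\beta$. Choose $\lambda=2C_A$, so that $C_A\int_0^\sigma k\le K(\sigma)/2$.

If the barrier was crossed, the exponent in (10) is at most $C_As-K(\sigma)/2$. If $n$ or $\mathcal E$ exceeded $P$, it is at most $C_As+K(T)/2-\min(2,\beta/4)s^4$. Both are below $-s^3/3$. This part therefore has $L^1$ norm at most $C^se^{-s^3/3}$.

The two errors together are smaller than $e^{-s^2}$. ∎

**Proposition 7.** *There are $A_1$ and $\tau>0$, depending only on $A_0$ and $\Omega,B,\beta,T$, such that $\mathbf A(t_0,s)$ implies $\mathbf B([t_0,t_0+\tau]\cap[0,T],s)$. Moreover, $\|e_k\|_*\le e^{-\sqrt s/4}$.*

*Proof.* Let $\mathcal G_t$ be the event that the auxiliary gas satisfies both of the following:

- At time $t_0$, no $k$-tuple with $k\le s$ lies in $\{f_k(t_0)>2A_0^ke^{-4\beta E}\}$.
- All velocities at time $t_0$, and all those emitted during $[t_0,t]$, satisfy $|v|^2\le s$.

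By first moments,
$$\mathbb P(\mathcal G_T^c)\le Cs\,\varepsilon^{-2s}e^{-s^2}+\varepsilon^{-C}e^{-\beta s}\le e^{-\beta s/2}.$$

Assign each particle a *past*, consisting at time $t_0$ of its own label. At a collision, both particles receive the union of their pasts. At a ring, add that ring as a new element of the ringing particle's past. If it is blocked, also add the past of the nearest blocker.

Let $F_k^a(t)$ be the part of $f_k(t)$ coming from $\mathcal G_t$ and from tuples whose joint past has $a$ elements. It vanishes for $k>a$. Write the balance for these tuples and discard the losses caused by outside particles or fast emissions. With $Q_{\varepsilon,i}$ and $J_i$ acting on particle $i$, this gives
$$\begin{aligned}&\Big(\partial_t+\sum v_i\cdot\nabla_{x_i}+\kappa\mathfrak c+\theta^{-1}\#\{\text{adsorbed}\}\Big)F_k^a\\&\quad\le\sum_{\rm flying}Q_{\varepsilon,i}F_{k+1}^a+\theta^{-1}\sum_{\rm adsorbed}\Big(J_iF_k^a+\iota F_k^{a-1}+\varepsilon^{-2}\int_{|x-x_i|<\varepsilon}F_{k+1}^{a-1}\,dx\,dv\Big).\end{aligned}$$
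At an emission, $F_k^a(y,v)\le M1_{|v|^2\le s}F_k^{a-1}(y)$. The collision boundary condition is unchanged. For $a\le s$,
$$F_k^a(t_0)\le2\cdot1_{a=k}\,A_0^ke^{-4\beta E}\prod_i1_{|v_i|^2\le s}.$$

Iterate these inequalities back to $t_0$, starting from $F_{k_0}^a$ with $a\le s$. Each step other than a release lowers the difference between the upper and lower indices by one or two. There are at most $k_0+n_w$ releases. The iteration therefore terminates, and each nonzero history satisfies
$$k_u\le a,\qquad a-k_0\le2n\le4a,\qquad\mathcal E\le as .$$
The last bound holds because $\mathcal E$ is the energy at $t_0$ plus the emitted energies.

These are histories of the process in §4.2 with $P=s^2$. They use only $Q_\varepsilon(\psi,\psi)$, $J\psi$, the $\iota$ and $m=1$ terms of (6), and nonexceptional wall hits. They always retain the particle when uncentring. The label "centred" is now only bookkeeping. The coefficients obey the bounds used in Lemma 5, so that lemma gives
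$$F_{k_0}^a\le4e^{-2\beta E}\exp\big(C_{A_0}(k_0+a\tau)-(a-k_0)\big).$$
With $\tau=1/(4C_{A_0})$ and a suitable $A_1$,
$$F_k^a\le A_1^k\,2^{-a}e^{-2\beta E}\qquad(a\le s). \tag{14}$$
The bound passes to traces along characteristics.

Consider the first time that some past has more than $\sqrt s$ elements. It is a collision or a ring. Just before it, the one or two particles involved have a joint past of size between $\sqrt s-1$ and $2\sqrt s$. By (14), the expected number of such events occurring while $\mathcal G_t$ holds is at most $\varepsilon^{-C}2^{-\sqrt s}$.

Thus, outside an event $\mathcal B$ of probability at most $\varepsilon^{-C}2^{-\sqrt s}$, the event $\mathcal G_T$ holds and all pasts have size at most $\sqrt s$ on the interval. For $k\le s^{1/3}$, the remainder $e_k=f_k-\sum_{a\le s}F_k^a$ comes only from $\mathcal B$. By Cauchy–Schwarz and (4),
$$\|e_k\|_*\le Ck^2\,\mathbb E[\mathcal W^{k+1}1_{\mathcal B}]\le e^{Ck\ell}\,2^{-\sqrt s/2}\le e^{-\sqrt s/4}.$$
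Summing (14) over $a$ finishes the proof. ∎

Now put $L=\lceil T/\tau\rceil$, $t_j=\min(j\tau,T)$, and
$$s_j=\lceil\ell^{10}\rceil^{\,20^{L-j}}\qquad(0\le j\le L).$$
The number $L$ is independent of $\varepsilon$, and $\mathbf A(0,s_0)$ holds.

Suppose $\mathbf A(t_i,s_i)$ holds for all $i\le j$. Proposition 7, applied on each interval, gives $\mathbf B([0,t_{j+1}],s_j)$. Proposition 6 then gives $\mathbf A(t_{j+1},s_{j+1})$. By induction,
$$\mathbf B([0,T],s_L^{20})\ \text{ holds.} \tag{15}$$

## 7. Proof of the theorem

**Convergence of the auxiliary gas.** Fix $k$. Call $Z\in\mathbb X^k$ *generic* if:

- all particles are flying, and $E\le s_L$;
- all speeds and relative speeds exceed $w$;
- the points $x_i-uv_i$ stay more than $\varepsilon$ apart for $0\le u\le T$.

The other configurations have measure tending to zero for the weight $e^{-2\beta E}$. By (15) and Lemma 1, their contributions to $f_k$ and $g^{\otimes k}$ tend to zero, uniformly in time.

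For generic $Z$, use the expansion of Proposition 6 with $s=s_L$. Histories that stop early contribute at most $e^{-s_L^2}$ in $L^1$.

Consider the histories that use only closing terms and nonexceptional wall hits. Their particles evolve independently, their weights are nonnegative, and they are neither killed nor stopped early. If the terminal function $f_m(0)$ is replaced by $f_0^{\otimes m}$, their sum is exactly $\prod_ig(t,z_i)$, by Duhamel's formula for (2). By (12), this replacement has relative error $O(k\varepsilon)$.

Every other history that reaches time zero has $q+\rho\ge1$, by (9). By (13), these histories contribute at most $C_k\varepsilon^ce^{-4\beta E}$. Together with Lemma 1, this gives
$$\sup_{t\le T}\|f_k(t)-f(t)^{\otimes k}\|_1\longrightarrow0 .$$

**Return to the original gas.** Couple the two gases so that they agree until the first removal. Apply (15) with $k=1,2$, in the interior and on $\Sigma$. The expected numbers of removals of cold particles, cold pairs and pairs with small impulse are bounded, respectively, by
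$$C\kappa\varepsilon^{-2}rw^3=C\varepsilon^{0.019},\qquad C\kappa\varepsilon^{-4}r^3w^3=C\varepsilon^{0.017},\qquad C\varepsilon^2 .$$
The last bound uses $\int p\,1_{p\le\varepsilon^2}\,d\omega\le\pi\varepsilon^4/|v-v_*|$. The errors $e_k$ contribute less than any power of $\varepsilon$.

The two gases therefore agree on $[0,T]$ with probability $1-O(\varepsilon^{0.017})$. The initial particle number $\mathcal N$ satisfies $\mathbb E(\varepsilon^2\mathcal N)^{2k}\le C_k$. Cauchy–Schwarz gives
$$\sup_{t\le T}\|f_k^\varepsilon(t)-f_k(t)\|_1\le C_k\varepsilon^{0.008},$$
which completes the proof. ∎
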